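# Hörmander's theorem in $L^p$, and failure of $L^p$ regularity of the Bergman projection on domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hörmander's weighted estimate for $\bar\partial$ holds in $L^p$, $1<p\le2$, on every pseudoconvex domain, in every degree, with constants independent of the dimension. For each $p>2$, solvability in $L^p$ fails on some bounded real-analytic pseudoconvex domain. We also give a bounded real-analytic pseudoconvex domain whose Bergman and Szegő projections are bounded on $L^p$ only for $p=2$.

## 1. Introduction

Khanh, Liu and Thuc [KLT] and Khanh and Tien [KT] proved sharp $L^p$ estimates for Bergman–Toeplitz operators on those classes of finite type domains where precise kernel estimates are known. Behind this work lies the question of how much of the $L^2$ theory of pseudoconvex domains survives in $L^p$ without such hypotheses. We answer the two basic forms of this question. Throughout, $p'=p/(p-1)$.

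### 1.1. The $\bar\partial$-equation

Hörmander [Hö] solved $\bar\partial$ in $L^2$ on every bounded pseudoconvex domain, with any plurisubharmonic (psh) weight. For $p\ne2$, the best previous results known to me are the following.

* $L^p$ estimates hold on special classes, such as strongly pseudoconvex domains [Ke], finite type domains in $\mathbb C^2$ [CNS], and convex domains of finite type [Cu].
* In one variable, Fornæss and Sibony [FS1] proved $L^p$ estimates with subharmonic weights for $1<p\le2$. Berndtsson [Be] included $p=1$.
* On general pseudoconvex domains in higher dimensions, only estimates with a loss were available; see [BD].
* For $p>2$ there are smooth counterexamples of infinite type [Si, FS1, FS2]. Du [Du] recently found a real-analytic counterexample for $p=\infty$.

Problem 6.3.1 of the Several Complex Variables Problem List [BFGK] reads: "Solve $\bar\partial$ in $L^p$ in bounded pseudoconvex domains, without necessarily smooth boundary, $1<p<2$." Our main theorem does this. Forms are normed so that the $d\bar z_J$, with $J$ increasing, are orthonormal.

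**Theorem A.** *Let $\Omega\subset\mathbb C^n$ be pseudoconvex, $1<p\le2$ and $1\le q\le n$. Let $\varphi$ be psh, with $i\partial\bar\partial\varphi\ge\lambda\, i\partial\bar\partial|z|^2$ as currents for a continuous function $\lambda>0$. For every $\bar\partial$-closed $(0,q)$-form $g$ for which the right side below is finite, there is $u\in L^p_{\rm loc}$ with $\bar\partial u=g$ and*
$$\int_\Omega|u|^p\lambda^{1-p/2}e^{-\varphi}dV\le\Big(\frac{pp'}{4q}\Big)^{p/2}\int_\Omega|g|^p\lambda^{1-p}e^{-\varphi}dV.\tag{1.1}$$
*Consequently, if $\Omega$ lies in a ball of radius $R$ and $\varphi\not\equiv-\infty$ is any psh function, one can solve $\bar\partial u=g$ with*
$$\|u\|_{L^p(\Omega,e^{-\varphi})}\le R\sqrt{\frac{e\,p'}{2q}}\;\|g\|_{L^p(\Omega,e^{-\varphi})}.\tag{1.2}$$

For $p=2$ these are Hörmander's estimates. The choice $\varphi=-a\log\operatorname{dist}(\cdot,\partial\Omega)$ covers the weighted spaces $L^p_a$ of [KT] for $a\ge0$.

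### 1.2. The Bergman projection

The Bergman projection $P$ is bounded on $L^p$, $1<p<\infty$, on strongly pseudoconvex domains [PS]. The same holds on finite type domains that lie in $\mathbb C^2$ [NRSW], are convex [MS], or have locally diagonalizable Levi form [CD].

The known bounded pseudoconvex domains on which $P$ is bounded only for $p=2$ are not smooth [Z1, Z2]. The smooth worm domains of [BŞ] have infinite type, and unboundedness is proved there only outside an interval around $2$.

Problems 2 and 3 of Zeytuncu's survey [Z2] ask whether every smooth bounded pseudoconvex domain admits some exponent $p\neq2$, and whether every finite type domain admits all $1<p<\infty$. Both answers are negative. Write $K(z)$ for the Bergman kernel on the diagonal.

**Theorem B.** *For integers $n\ge3$ and $m\ge4$, let*
$$\Omega_m=\{z\in\mathbb C^n:\ |z_1|^4|z_2|^2+|z_1|^{2m}+|z_2|^{2m}+|z_3|^2+\dots+|z_n|^2<1\}.$$
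*This is a bounded pseudoconvex complete Reinhardt domain with real-analytic boundary, of D'Angelo type at most $2m$. Let $1<p\le r<\infty$.*

1. *The Toeplitz operator $Tf=P(K^{1/r-1/p}f)$ is bounded from $L^p$ to $L^r$ if and only if $r=2$. In particular, **$P$ is bounded on $L^p(\Omega_m)$ only for $p=2$.***
2. *The Szegő projection for surface measure is bounded on $L^p(\partial\Omega_m)$ only for $p=2$.*
3. *If $p<2$ and $m>1+4p/(2-p)$, the canonical ($L^2$-minimal) solution operator for $\bar\partial$ on closed $(0,1)$-forms is unbounded on $L^p$.*

On the domains of [KLT, KT], the operator $T$ is bounded for all $1<p\le r<\infty$. Thus that result extends to all finite type domains exactly when $r=2$. Part 3 shows that the canonical solution cannot yield Theorem A.

Finally, the restriction $p\le2$ in Theorem A is necessary even for real-analytic domains, which have finite type by [DF].

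**Theorem C.** *For every $2<p<\infty$ there are a bounded pseudoconvex domain in $\mathbb C^3$ with real-analytic boundary and a closed $(0,1)$-form $g\in L^p$ on it such that $\bar\partial u=g$ has no solution in $L^p$.*

I do not settle the endpoint $p=1$, and I do not claim that the solution in Theorem A depends linearly on $g$.

### 1.3. Method

The extremal problem dual to Theorem A produces a closed form $f$ for which the divergence of $|f|^{p-2}f$ is known. We apply Hörmander's identity to $f$ with a regularization of the additional weight $(2-p)\log|f|$.

Berndtsson and Păun [BP] used weights of this shape in their $L^p$ extension theorem. There $f$ is holomorphic, so the weight is psh. Here it is not psh. However, after one integration by parts, all unfavorable terms in its Hessian involve only $\bar z$-derivatives of $f$ and the known divergence. For $p>1$, the gradient term in Hörmander's identity absorbs those derivatives.

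## 2. The basic inequality

The case $p=2$ of Theorem A is Hörmander's theorem, so in §§2–4 we assume $1<p<2$. Put
$$s=1-\frac p2\in\Big(0,\frac12\Big),\qquad C_p^2=1+\frac{s^2}{1-2s}=\frac{pp'}4 .$$

Write $\partial_j=\partial/\partial z_j$ and $\bar\partial_j=\partial/\partial\bar z_j$. Inner products are linear in the first entry. Let $e_j=d\bar z_j\wedge\cdot$, and let $\iota_j$ be its adjoint. Then
$$e_j\iota_k+\iota_ke_j=\delta_{jk},\qquad \Big|\sum_j\xi_j\iota_jf\Big|\le|\xi||f|.$$
For a smooth real function $\phi$, set
$$\vartheta_\phi f=-e^{\phi}\sum_j\iota_j\partial_j(e^{-\phi}f),\qquad
\Theta_\phi(f)=\sum_{j,k}\partial_j\bar\partial_k\phi\,\langle\iota_jf,\iota_kf\rangle,\qquad
|\bar\nabla f|^2=\sum_k|\bar\partial_kf|^2 .$$
The operator $\vartheta_\phi$ is the formal adjoint of $\bar\partial$ in $L^2(e^{-\phi})$. If $i\partial\bar\partial\phi\ge\lambda\,i\partial\bar\partial|z|^2$, then $\Theta_\phi(f)\ge q\lambda|f|^2$ on $(0,q)$-forms. For compactly supported Lipschitz forms $F$, Hörmander's identity [Hö] states that
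$$\int(|\vartheta_\phi F|^2+|\bar\partial F|^2)e^{-\phi}dV=\int(|\bar\nabla F|^2+\Theta_\phi(F))e^{-\phi}dV.\tag{2.1}$$

To a $(0,q)$-form $f$ we associate
$$S=1+|f|^2,\qquad \omega=S^{-s},\qquad G=\Gamma(f):=\omega^{1/2}f,\qquad \Psi(f):=\omega f.$$
The map $\Gamma$ is a diffeomorphism of the space of $(0,q)$-covectors. The real differentials of $\Gamma$ and $\Psi$ are symmetric. Computing their radial and tangential eigenvalues gives
$$\tfrac12\omega^{1/2}\le D\Gamma\le\omega^{1/2},\qquad (p-1)\omega\le D\Psi\le\omega.\tag{2.2}$$
We also have
$$1\le\omega^{-1}\le S^{p/2}\le1+|G|^2,\qquad|\omega f|^{p'}\le S^{p/2}.\tag{2.3}$$

**Lemma 1.** *Let $\varphi$ be smooth and psh on an open set $D$, and suppose $G\in W^{1,2}_{\rm loc}(D)$. Then $f,\omega f\in W^{1,1}_{\rm loc}$. For every compactly supported Lipschitz function $\chi\ge0$,*
$$\big\|\chi\,\Theta_\varphi(G)^{1/2}\big\|\le C_p\Big\|\chi\omega^{-1/2}|\vartheta_\varphi(\omega f)|+\chi\omega^{1/2}|\bar\partial f|+(2+s^{-1})S^{p/4}|\bar\partial\chi|\Big\|,\tag{2.4}$$
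*where the norms are those of $L^2(e^{-\varphi})$.*

*Proof.* Assume first that $f$ is smooth. Put
$$\phi=\varphi+s\log S,\qquad d\nu=e^{-\phi}dV=\omega e^{-\varphi}dV,\qquad Y=\vartheta_\phi f=\omega^{-1}\vartheta_\varphi(\omega f),$$
$$\tau_{jk}=\langle\iota_jf,\iota_kf\rangle,\qquad a_k=\frac{\langle\bar\partial_kf,f\rangle}S,\qquad b_k=\frac{\langle\partial_kf,f\rangle}S,\qquad A=S^{1/2}|a|.$$
Then $0\le(\tau_{jk})\le S\cdot\mathrm{Id}$ and $|a||f|\le A\le|\bar\nabla f|$.

*Step 1: the Hessian of $\log S$.* We have $\bar\partial_k\log S=a_k+\bar b_k$, and
$$\partial_j\bar b_k=\frac{\langle\partial_jf,\partial_kf\rangle+\langle f,\bar\partial_j\partial_kf\rangle}{S}-\bar b_k(b_j+\bar a_j),$$
$$\overline{\partial_ka_j}=\frac{\langle\bar\partial_kf,\bar\partial_jf\rangle+\langle f,\partial_k\bar\partial_jf\rangle}{S}-\bar a_j(a_k+\bar b_k).$$
Subtracting these two formulas gives
$$\partial_j\bar\partial_k\log S=\partial_ja_k+\overline{\partial_ka_j}+H^+_{jk}-H^-_{jk},$$
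where
$$H^+_{jk}=\frac{\langle\partial_jf,\partial_kf\rangle}S-b_j\bar b_k,\qquad
H^-_{jk}=\frac{\langle\bar\partial_kf,\bar\partial_jf\rangle}S-\bar a_ja_k .$$
Both matrices are positive semidefinite by Cauchy–Schwarz. Also $S\operatorname{tr}H^-=|\bar\nabla f|^2-A^2$. Therefore
$$\Theta_{\log S}(f)\ge2\operatorname{Re}\sum_{j,k}(\partial_ja_k)\tau_{jk}-|\bar\nabla f|^2+A^2.\tag{2.5}$$

*Step 2: integration by parts.* Since $\sum_je_j\iota_k\bar\partial_jf=\bar\partial_kf-\iota_k\bar\partial f$, we have
$$e^{\phi}\sum_j\partial_j(\tau_{jk}e^{-\phi})=-\langle Y,\iota_kf\rangle+S\bar a_k-\langle f,\iota_k\bar\partial f\rangle .$$
Set $B_0=\chi|Y|+\chi|\bar\partial f|+2|\bar\partial\chi||f|$. Integrating by parts in $z_j$ and using $|a||f|\le A$, we obtain
$$\operatorname{Re}\int\chi^2\sum_{j,k}(\partial_ja_k)\tau_{jk}\,d\nu\ge-\int(\chi^2A^2+\chi AB_0)\,d\nu.\tag{2.6}$$

*Step 3: absorption.* For $F=\chi f$,
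$$|\vartheta_\phi F|^2+|\bar\partial F|^2\le B_0^2,\qquad
|\bar\nabla F|^2\ge\chi^2|\bar\nabla f|^2-2\chi AS^{1/2}|\bar\partial\chi|.$$
Put $B=B_0+s^{-1}S^{1/2}|\bar\partial\chi|$. Since $s>0$, we can combine (2.1), (2.5) and (2.6) to get
$$\begin{aligned}
\int B^2d\nu&\ge\int\Big[\chi^2\Theta_\varphi(f)+(1-s)\chi^2|\bar\nabla f|^2-s\chi^2A^2-2s\chi AB\Big]d\nu\\
&\ge\int\Big[\chi^2\Theta_\varphi(f)+(1-2s)\chi^2A^2-2s\chi AB\Big]d\nu\\
&\ge\int\chi^2\Theta_\varphi(f)\,d\nu-\frac{s^2}{1-2s}\int B^2d\nu .
\end{aligned}$$
This implies (2.4), because $\omega\Theta_\varphi(f)=\Theta_\varphi(G)$ and $\omega S=S^{p/2}$.

*Step 4: approximation.* For smooth $G$, the chain rule and (2.2) give
$$\nabla f=\omega^{-1/2}M_1(G)\nabla G,\qquad\nabla(\omega f)=\omega^{1/2}M_2(G)\nabla G,\tag{2.7}$$
where $M_1,M_2$ are bounded continuous matrix functions.

In general, take smooth $G_l\to G$ in $W^{1,2}_{\rm loc}$ and almost everywhere, and set $f_l=\Gamma^{-1}(G_l)$. By (2.3) and dominated convergence, the quantities $M_i(G_l)\nabla G_l$, $\omega_l^{\pm1/2}$ and $S_l^{p/4}$ converge in $L^2_{\rm loc}$ to the corresponding quantities for $G$. Hence (2.7) holds for $f$ in the sense of distributions, and both sides of (2.4) pass to the limit. ∎

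## 3. Interior regularity

The next lemma adapts the standard difference quotient argument for the $p$-Laplacian.

**Lemma 2.** *If $f\in L^p_{\rm loc}(D)$, $\bar\partial f=0$ and $\vartheta_0(\omega f)\in L^{p'}_{\rm loc}(D)$, then $G\in W^{1,2}_{\rm loc}(D)$.*

*Proof.* We have $\bar\partial\vartheta_0+\vartheta_0\bar\partial=-\Delta/4$. Let $E$ be convolution with the standard fundamental solution of $-\Delta/4$, followed by $\vartheta_0$. Write $\Delta_hF(z)=F(z+h)-F(z)$. For compactly supported $F\in L^p(\mathbb C^n)$,
$$F=\bar\partial EF+E\bar\partial F,\qquad\|\Delta_hEF\|_p\le|h|\,\|\nabla EF\|_p\le C|h|\,\|F\|_p,$$
by the Calderón–Zygmund inequality.

Take real $\eta,\zeta\in C_c^\infty(D)$ with $\zeta=1$ near $\operatorname{supp}\eta$. The form $\tilde\alpha=\zeta\omega f$ is compactly supported, and both $\tilde\alpha$ and $\vartheta_0\tilde\alpha$ lie in $L^{p'}$. For small $h$ let $F=\eta^2\Delta_hf$, so that $\bar\partial F=2\eta\,\bar\partial\eta\wedge\Delta_hf$. Then
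$$\Big|\int\langle F,\Delta_h\tilde\alpha\rangle\Big|
=\Big|\int\langle\Delta_{-h}EF,\vartheta_0\tilde\alpha\rangle+\int\langle\Delta_{-h}E\bar\partial F,\tilde\alpha\rangle\Big|
\le C|h|\,\|\eta\Delta_hf\|_p.\tag{3.1}$$

Define
$$W_h=\int_0^1(1+|f+t\Delta_hf|^2)^{-s}dt,\qquad I_h=\int\eta^2W_h|\Delta_hf|^2 .$$
By (2.2),
$$(p-1)I_h\le\operatorname{Re}\int\langle F,\Delta_h\tilde\alpha\rangle<\infty,\qquad\|\eta\Delta_hG\|_2^2\le I_h.$$
Moreover, $W_h^{-p/(2-p)}\le(1+|f|^2+|f(\cdot+h)|^2)^{p/2}$, whose integral over $\operatorname{supp}\eta$ is bounded uniformly in $h$. Hölder's inequality therefore gives $\|\eta\Delta_hf\|_p\le CI_h^{1/2}$.

Now (3.1) yields $I_h\le C|h|I_h^{1/2}$. Hence $\|\eta\Delta_hG\|_2\le C|h|$. Since $|G|^2\le S^{p/2}\in L^1_{\rm loc}$, the lemma follows. ∎

## 4. Proof of Theorem A

Fix a smooth strictly psh exhaustion function $\rho$ of $\Omega$. We first work on a sublevel set $D=\{\rho<j\}$. Put $d=j-\rho$, and suppose that
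$$\varphi=\varphi_0+d^{-2},$$
where $\varphi_0$ is smooth and psh near $\overline D$. Suppose also that $\Theta_{\varphi_0}(f)\ge\Lambda|f|^2$ on $(0,q)$-forms, with $\Lambda$ continuous and positive on $\overline D$. Then, for some $c>0$,
$$\Theta_\varphi(f)\ge(\Lambda+cd^{-3})|f|^2.\tag{4.1}$$
Let $d\mu=e^{-\varphi}dV$, a finite measure on $D$. Let $Z$ be the closed subspace of $\bar\partial$-closed $(0,q)$-forms in $L^p(\mu)$.

**Step 1: an extremal problem.** Fix a smooth compactly supported $(0,q)$-form $\beta$ on $D$, and put $v=\vartheta_\varphi\beta$. The functional
$$f\longmapsto\int\Big[\frac1p(1+|f|^2)^{p/2}-\operatorname{Re}\langle f,\beta\rangle\Big]d\mu$$
is convex, continuous and coercive on the reflexive space $Z$. It therefore has a minimizer $f$, which satisfies
$$\int\langle g,\omega f\rangle\,d\mu=\int\langle g,\beta\rangle\,d\mu\qquad\text{for all }g\in Z.\tag{4.2}$$
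Taking $g$ to be $\bar\partial$ of a test form shows that $\vartheta_\varphi(\omega f)=v$. By (2.3), $\omega f\in L^{p'}(\mu)$, and hence $\vartheta_0(\omega f)\in L^{p'}_{\rm loc}$. Lemmas 2 and 1 thus apply to $f$. Note also that $G$ and $\omega^{-1/2}v$ lie in $L^2(\mu)$.

**Step 2: removing the cutoff.** In this step norms are in $L^2(\mu)$, and constants $C$ do not depend on $t$. For $0<\varepsilon<t$, apply (2.4) with $\chi=\min\{1,(d-\varepsilon)_+/t\}$, and let $\varepsilon\downarrow0$. With $\chi_t=\min\{1,d/t\}$, this gives
$$X_t:=\|\chi_t\Theta_\varphi(G)^{1/2}\|\le C_p\|\omega^{-1/2}v\|+Ct^{-1}\big\|(1+|G|)\mathbf 1_{\{d<2t\}}\big\|<\infty.$$
On $\{d<2t\}$ we have $\chi_t\ge d/(2t)$. So (4.1) gives $\chi_t^2\Theta_\varphi(G)\ge c|G|^2/(8t^3)$ there, and
$$t^{-1}\|G\mathbf 1_{\{d<2t\}}\|\le C\sqrt t\,X_t .$$
Also $t^{-2}\mu\{d<2t\}\to0$, because of the factor $e^{-1/d^2}$ in $\mu$. Therefore
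$$(1-C\sqrt t)X_t\le C_p\|\omega^{-1/2}v\|+o(1).$$
Letting $t\downarrow0$, we obtain
$$\int\Lambda|G|^2d\mu\le C_p^2\int|v|^2S^s\,d\mu.\tag{4.3}$$

**Step 3: duality.** Put
$$M=\int\Lambda S^{p/2}d\mu,\qquad M_0=\int\Lambda\,d\mu,\qquad\|v\|_*=\Big(\int|v|^{p'}\Lambda^{1-p'/2}d\mu\Big)^{1/p'} .$$
Then $M_0\le M<\infty$. By (2.3), (4.3) and Hölder's inequality with exponents $p'/2$ and $p/(2-p)$,
$$M\le M_0+C_p^2\|v\|_*^2M^{1-2/p'}.$$
Dividing by $M^{1-2/p'}$ gives $M^{2/p'}\le M_0^{2/p'}+C_p^2\|v\|_*^2$.

By (2.3), $\int\Lambda|\omega f|^{p'}d\mu\le M$. So (4.2) implies, for every $g\in Z$,
$$\Big|\int\langle g,\beta\rangle d\mu\Big|\le\Big(\int|g|^p\Lambda^{1-p}d\mu\Big)^{1/p}\big(M_0^{2/p'}+C_p^2\|\vartheta_\varphi\beta\|_*^2\big)^{1/2}.$$
This holds for every test form $\beta$. Replace $\beta$ by $L\beta$, divide by $L$, and let $L\to\infty$:
$$\Big|\int\langle g,\beta\rangle d\mu\Big|\le C_p\Big(\int|g|^p\Lambda^{1-p}d\mu\Big)^{1/p}\|\vartheta_\varphi\beta\|_* .$$

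Under the pairing given by $\mu$, the norm dual to $\|\cdot\|_*$ is that of $L^p(\Lambda^{1-p/2}\mu)$. The Hahn–Banach theorem now gives $u$ with $\int\langle u,\vartheta_\varphi\beta\rangle d\mu=\int\langle g,\beta\rangle d\mu$ for all $\beta$, that is, $\bar\partial u=g$, and
$$\int_D|u|^p\Lambda^{1-p/2}d\mu\le C_p^p\int_D|g|^p\Lambda^{1-p}d\mu.\tag{4.4}$$

**Step 4: general weights and domains.** Now let $\varphi,\lambda,g$ be as in Theorem A, and put $D_j=\{\rho<j\}$ for large $j$. Choose $\varepsilon_j\downarrow0$ so that the standard mollification $\varphi_{\varepsilon_j}$ is defined near $\overline{D_j}$ and has complex Hessian at least $(1-1/j)\lambda$ on $\overline{D_j}$. The weights
$$\varphi^{(j)}=\varphi_{\varepsilon_j}+(j-\rho)^{-2}$$
decrease to $\varphi$. By (4.4) with $\Lambda=q(1-1/j)\lambda$, there are solutions $u_j$ on $D_j$ with
$$\int_{D_j}|u_j|^p\lambda^{1-p/2}e^{-\varphi^{(j)}}\le\Big(\frac{C_p^2}{q(1-1/j)}\Big)^{p/2}\int_\Omega|g|^p\lambda^{1-p}e^{-\varphi}.$$

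For $j\ge k$, the same bound holds with $D_k$ and $\varphi^{(k)}$ on the left. A subsequence therefore converges weakly in $L^p_{\rm loc}(\Omega)$ to a solution $u$. Weak lower semicontinuity for each fixed $k$, followed by monotone convergence in $k$, gives (1.1).

To get (1.2), centre the ball at $0$ and apply (1.1) to $\varphi+t|z|^2$ with $\lambda=t=p/(2R^2)$. ∎

## 5. Proof of Theorem B

The domain $\Omega=\Omega_m$ is an asymmetric variant of Herbort's example [He]. The asymmetry produces two polydiscs of very different volumes on which $z_1$ has the same $L^2$ norm.

We have $\Omega=\{|F|^2<1\}$ with $F=(z_1^2z_2,z_1^m,z_2^m,z_3,\dots,z_n)$, so $\Omega$ is pseudoconvex. The boundary is smooth because the radial derivative of $|F|^2$ is positive there.

To bound the type, let $\gamma$ be a nonconstant holomorphic curve with $\gamma(0)\in\partial\Omega$, and let $\nu$ be the order of $F\circ\gamma-F(\gamma(0))$. Then $|t|^{2\nu}$ occurs in the Taylor series of $|F(\gamma(t))|^2$, and $\nu\le m\operatorname{ord}(\gamma-\gamma(0))$. So the type is at most $2m$.

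Write $z=(z',w)$ with $w=z_n$, and $\Omega=\{Q(z')+|w|^2<1\}$. Below, $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $\varepsilon$ but not on $t$ or $\delta$.

**An upper bound.** For $a\ge2$ and $0<t\le1$, we claim that
$$\int_{Q<t}|z_1|^a\,dV(z')\lesssim t^{n-2-\varepsilon}.\tag{5.1}$$
Since $|z_1|<1$, it suffices to treat $a=2$. With $x=|z_1|^4$ and $y=|z_2|^2$, the integral is at most a constant times
$$t^{n-3}\operatorname{area}\{(x,y)\in(0,1)^2:xy<t\}=t^{n-2}\log(e/t).$$
This proves (5.1). Integrating over level sets of $Q$ then gives
$$\int_{Q<1}|z_1|^ae^{-Q/(2\delta)}dV(z')\lesssim\delta^{n-2-\varepsilon}\qquad(a\ge2,\ 0<\delta<1).\tag{5.2}$$

**Two polydiscs.** Let $\Pi_1,\Pi_2\subset\mathbb C^{n-1}$ be the polydiscs centred at $0$ with respective polyradii
$$\frac1{4n}\big(\delta^{\frac1{2m}},\delta^{\frac12-\frac1m},\delta^{\frac12},\dots,\delta^{\frac12}\big),\qquad
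\frac1{4n}\big(\delta^{\frac{m-1}{4m}},\delta^{\frac1{2m}},\delta^{\frac12},\dots,\delta^{\frac12}\big).$$
On $2\Pi_i$, each of the $n$ terms of $Q$ is at most $\delta/(4n^2)$, so $Q<\delta/2$. If $\ell_i$ denotes the first radius of $\Pi_i$, then
$$\ell_i^2|\Pi_i|\approx\delta^{n-2},\qquad|\Pi_2|/|\Pi_1|=\delta^{-\kappa},\qquad\kappa=\frac{m-3}{2m}>0.\tag{5.3}$$

**Proof of part 1.** Let $z^\delta=(0,1-\delta)$ and
$$E_i=\Pi_i\times\{|w-(1-\delta)|<\delta/4\}.$$
The concentric double of $E_i$ lies in $\Omega$. The mean value inequality therefore gives $K\le|E_i|^{-1}$ on $E_i$. By (5.3), $\ell_i^2|E_i|\approx\delta^n$.

Let $k_\delta$ be the element of the Bergman space $A^2(\Omega)$ representing the functional $H\mapsto\partial_1H(z^\delta)$. Put $h_i=z_1\mathbf 1_{E_i}$. Taylor expansion on $E_i$ gives $\langle H,h_i\rangle=\frac12\ell_i^2|E_i|\,\partial_1H(z^\delta)$ for $H\in A^2$. Hence
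$$Ph_i=\tfrac12\ell_i^2|E_i|\,k_\delta.\tag{5.4}$$

To bound $\|k_\delta\|_2$ from below, take $H=z_1\delta^n(1+\delta-w)^{-n}$, for which $\partial_1H(z^\delta)=2^{-n}$. By (5.1) and the inequality $1-|w|^2\le2|1+\delta-w|$,
$$\|H\|_2^2\lesssim\delta^{2n}\int_{|w|<1}|1+\delta-w|^{-n-2-\varepsilon}dV(w)\lesssim\delta^{n-\varepsilon}.$$
Thus $\|k_\delta\|_2^2\gtrsim\delta^{\varepsilon-n}$, and (5.4) gives $\langle Ph_i,h_j\rangle=\langle Ph_i,Ph_j\rangle\gtrsim\delta^{n+\varepsilon}$.

The function $f_i=K^{1/p-1/r}h_i$ satisfies $Tf_i=Ph_i$ and $\|f_i\|_p\le\ell_i|E_i|^{1/r}$. Also $\|h_j\|_{r'}\le\ell_j|E_j|^{1-1/r}$. Consequently
$$\|T\|_{L^p\to L^r}\ge\frac{\langle Ph_i,h_j\rangle}{\|f_i\|_p\|h_j\|_{r'}}\gtrsim\delta^\varepsilon\Big(\frac{|E_i|}{|E_j|}\Big)^{1/2-1/r}.$$
For one of the two orderings of $\{i,j\}=\{1,2\}$, the right side equals $\delta^{\varepsilon-\kappa|1/2-1/r|}$. If $r\ne2$ and $\varepsilon$ is small, this tends to infinity as $\delta\to0$.

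If $r=2$, the pointwise bound $|H|\le K^{1/2}\|H\|_2$ for $H\in A^2$ gives
$$\int|K^{1/2-1/p}H|^{p'}=\int|H|^2\big(|H|K^{-1/2}\big)^{p'-2}\le\|H\|_2^{p'}.$$
So $T^*=K^{1/2-1/p}P$ maps $L^2$ boundedly to $L^{p'}$, and $T$ is bounded. This argument works on every bounded domain.

**Proof of part 2.** We test on monomials, as in [Z1]. Let $M_N=z_1w^N$ and $\delta=1/N$. In this part, norms are taken on $\partial\Omega$.

The monomials form an orthogonal basis of the Hardy space. Averaging over the torus against the character of $M_N$ is a contraction of $L^p(\partial\Omega)$. Its composition with the Szegő projection is the orthogonal projection onto $\mathbb CM_N$. Boundedness of the Szegő projection on $L^p$ would therefore imply
$$\|M_N\|_p\|M_N\|_{p'}\lesssim\|M_N\|_2^2.\tag{5.5}$$

Where $|w|\ge1/2$, surface measure is comparable to $dV(z')\,d\arg w$. Elsewhere $|M_N|\le2^{-N}$. Hence (5.2) gives $\|M_N\|_2^2\lesssim\delta^{n-2-\varepsilon}$.

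On the part of the boundary over $\Pi_i$ we have $|w|^N\approx1$. So
$$\|M_N\|_p\|M_N\|_{p'}\gtrsim\ell_i|\Pi_i|^{1/p}\,\ell_j|\Pi_j|^{1/p'}\approx\delta^{n-2}\big(|\Pi_i|/|\Pi_j|\big)^{1/p-1/2}.$$
For $p\ne2$, this contradicts (5.5), by (5.3).

**Proof of part 3.** Norms are again taken on $\Omega$. Let $U=|z_1|^2M_N$. Then $|U|\le|\bar\partial U|=|z_1M_N|$. By torus symmetry,
$$PU=c_NM_N,\qquad c_N=\|z_1M_N\|_2^2/\|M_N\|_2^2.$$
The canonical solution for the datum $\bar\partial U$ is $U-PU$. An $L^p$ bound for it would give
$$c_N\|M_N\|_p\lesssim\|z_1M_N\|_p.\tag{5.6}$$

We integrate first in $w$, using
$$\int_{|w|^2<1-Q}|w|^{Np}dV(w)=\frac{2\pi}{Np+2}(1-Q)^{Np/2+1}.\tag{5.7}$$
Then (5.2) supplies upper bounds, and restriction to $\Pi_1$ or $\Pi_2$ supplies lower bounds:
$$c_N\gtrsim\delta^\varepsilon\ell_1^2,\qquad\|M_N\|_p^p\gtrsim\delta^{n-1}\ell_2^{\,p-2},\qquad\|z_1M_N\|_p^p\lesssim\delta^{n-1-\varepsilon}.$$
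Thus (5.6) forces $p/m\ge(2-p)(m-1)/(4m)$, contrary to the hypothesis. ∎

## 6. Proof of Theorem C

Following Sibony [Si] and Du [Du], we cut off a meromorphic function near its poles. For an integer $k\ge3$, let
$$\Omega=\{(z_1,z_2,w):\ |z_1^2-z_2^{2k}|^2+|z_2|^{2k^2}+|w|^2<1\}.$$
This set is bounded and pseudoconvex. Each of the three terms is homogeneous of positive degree under $(z_1,z_2,w)\mapsto(t^kz_1,tz_2,tw)$. Hence $\Omega$ is connected and has smooth real-analytic boundary.

For large integers $N$, put
$$\delta=1/N,\qquad a=\delta^{1/(4k)},\qquad b=\delta^{1/(2k^2)},$$
so that $a/b\to0$. Take $\chi\in C^\infty(\mathbb C)$ equal to $0$ on $\{|\zeta|\le1\}$ and to $1$ on $\{|\zeta|\ge2\}$. Define
$$U=w^N\,\frac{z_1}{z_2}\,\chi(z_2/a).$$
Integrate in $w$ as in (5.7), then substitute $z_1=a^k\zeta_1$ and $z_2=a\zeta_2$. This gives
$$\|\bar\partial U\|_p^p\lesssim\delta a^{-2p}\int_{|z_2|\le2a}|z_1|^pe^{-N|z_1^2-z_2^{2k}|^2}dV(z_1,z_2)\lesssim\delta\,a^{(k-2)p+2k+2}.\tag{6.1}$$

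Any solution of $\bar\partial u=\bar\partial U$ has the form $u=U-H$ with $H$ holomorphic. Put $\xi=z_1^2-z_2^{2k}$. The part of $H$ that is odd in $z_1$ can be written $z_1\tilde H(\xi,z_2,w)$, with $\tilde H$ holomorphic on
$$\tilde\Omega=\{|\xi|^2+|z_2|^{2k^2}+|w|^2<1\}.$$
Taking the odd part does not increase the $L^p$ norm. The two-to-one change of variables from $z_1$ to $\xi$ therefore gives
$$\|u\|_p^p\ge\frac12\int_{\tilde\Omega}\Big|\frac{w^N\chi(z_2/a)}{z_2}-\tilde H\Big|^p\,|\xi+z_2^{2k}|^{(p-2)/2}\,dV.$$

Restrict this integral to the region
$$|\xi|<\tfrac12\delta^{1/2},\qquad b/4<|z_2|<b/2,\qquad1-2\delta<|w|^2<1-\delta,$$
whose volume is comparable to $\delta^2b^2$. For large $N$ we have $\chi(z_2/a)=1$, $|w|^N\approx1$ and $|\xi+z_2^{2k}|\approx b^{2k}$ there.

For these $(\xi,w)$, the function $\tilde H$ is holomorphic on the whole disc $|z_2|<b/2$. It therefore does not affect the Fourier coefficient of index $-1$ on circles in $z_2$. So the mean of $|w^N/z_2-\tilde H|^p$ over each circle in the region is at least $|w|^{Np}|z_2|^{-p}$. Hence
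$$\|u\|_p^p\gtrsim\delta^2b^{(k-1)(p-2)}.\tag{6.2}$$

By (6.1) and (6.2), every solution satisfies $\|u\|_p^p\gtrsim N^{\sigma}\|\bar\partial U\|_p^p$, where
$$\sigma=\frac{p-2}4-\frac{p-1}{2k}-\frac{(k-1)(p-2)}{2k^2}.$$
Given $p>2$, choose $k$ so large that $\sigma>0$. Then no uniform $L^p$ estimate holds on $\Omega$. By the open mapping theorem, $\bar\partial$ cannot map the Banach space $\{u\in L^p:\bar\partial u\in L^p\}$ onto the space of closed $(0,1)$-forms in $L^p$. ∎
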